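\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\git}{/\!\!/}

\begin{document}

\title[Integral points of character varieties]{Coxeter elements and the integral points of character varieties of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

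\begin{abstract}
Coccia and Litt conjectured that integral points are potentially Zariski dense in relative character varieties, and proved this for $SL_2$ and $PGL_2$. We prove the conjecture for all curves and all Chevalley groups. Our main result shows that usually no field extension is needed. For a simple simply connected group $G$, the representations into $G(\bZ)$ are Zariski dense among all representations of a closed surface group of genus at least $2$. With punctures and arbitrary integral boundary data, the same holds over any ring of integers containing the data, for $SL_{r+1}$ ($r\ge2$) in genus at least $2$, and for every $G$ of rank at least $3$ in genus at least $3$. The tools are the Steinberg cross-section and Kostant's Cartan subalgebras in apposition.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to apply the Lie theory of Coxeter elements to a Diophantine question about local systems. The question is whether the local systems on a curve which are defined over a fixed ring of integers are Zariski dense among all local systems with the same boundary data.

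Simpson \cite{Si} conjectured that rigid local systems on projective varieties are integral. Coccia and Litt \cite{CL} proposed an extension to character varieties of any dimension: for every Chevalley group $G$, every smooth variety, and all integral boundary data, the integral points of the relative character variety become Zariski dense after a finite extension of the number field. They proved this for $SL_2$ and $PGL_2$, by reducing to curves and finding an integral point with a dense mapping class group orbit. For $SL_2$ the arithmetic of these varieties had been studied by Whang \cite{Wh}. Ghosh and Sarnak \cite{GS} showed that for the punctured torus integer points may be absent even when there is no congruence obstruction.

In higher rank, de Jong and Esnault \cite{dJE} obtained $\ell$-adic integral points. Long and Thistlethwaite \cite{LT} and Audibert \cite{Au} constructed particular integral representations with Zariski dense image. Audibert and Zshornack \cite{AZ} used twist flows to prove the density of rational points in Hitchin components. These results do not give density of integral points in the moduli space.

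We prove three statements about a curve of genus $g$ with $n$ punctures. In the first two, $G$ is simple and simply connected of rank $r$.

\smallskip
(I) \emph{Density without extension} (Theorem \ref{thm:main}). If the boundary data lie in the ring of integers $\cO_K$, then the representations into $G(\cO_K)$ are Zariski dense, provided that $n=0$ and $g\ge2$, or $G=SL_{r+1}$ with $r\ge2$ and $g\ge2$, or $r\ge3$ and $g\ge3$.

\smallskip
(II) \emph{Prescribed conjugacy classes} (Theorem \ref{thm:classes}). Potential density holds with arbitrary integral conjugacy classes at the punctures if $g\ge3$, and with semisimple ones if $g\ge2$.

\smallskip
(III) \emph{The conjecture for curves} (Theorem \ref{thm:conj}). The conjecture of Coccia and Litt holds for every curve and every Chevalley group.

\smallskip
The idea comes from the study of the tt*-Toda equations by Guest and Ho \cite{GH}. They showed that the Stokes data of those equations form a Steinberg cross-section, so that the data can be recovered from the characters of one group element. They organized this cross-section by means of Kostant's Cartan subalgebra in apposition and the rays of the Coxeter plane. No differential equation appears below, but the same structure is used twice: once to deform integral points, and once to construct them.

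After recalling the background in section \ref{back}, we show in section \ref{cox} that apposition forces certain cocycles to be coboundaries. The point is that the whole cross-section can be contracted to a Coxeter element, where the computation is immediate. In section \ref{handle} we deduce that one suitable integral point in genus $g-1$ produces a Zariski dense set of integral points in genus $g$. The passage from Dehn twists to twist flows used there is due to Goldman and Xia \cite{GX}, and is also central to \cite{CL}.

In section \ref{exist} we construct the required point for all boundary data. The cross-section is defined over $\bZ$, so it supplies boundary monodromies without extracting eigenvalues. The position of the simple roots in the Coxeter plane helps us to write their product as one or two commutators. The applications are collected in section \ref{appl}.

Two auxiliary arguments are placed in appendices. Appendix \ref{irr} proves an irreducibility statement by the method of Liebeck and Shalev. Appendix \ref{gal} proves the punctured case of (III), using decompositions of the kind introduced by Deodhar \cite{De} and applied to character varieties by Mellit \cite{Me}. That argument is comparatively soft, and special cases of it may be known to experts. It does not apply to closed curves and it does not give (I). We know of no earlier proof of (I) in higher rank, or of (III) for general $G$. We do not prove the conjecture for arbitrary varieties of higher dimension.

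\section{Background on character varieties and regular elements}\label{back}

\noindent{\em Background on character varieties}

A Chevalley group means a split connected reductive group over $\bZ$. Number fields are subfields of $\bC$, and varieties are identified with their complex points. Let $\Sigma_{g,n}$ be a surface of genus $g$ with $n$ punctures, and let
\[
\pi=\pi_1(\Sigma_{g,n})=\langle a_i,b_i,m_j \mid [a_1,b_1]\cdots[a_g,b_g]\,m_1\cdots m_n=1\rangle,
\]
where $[x,y]=xyx^{-1}y^{-1}$. For conjugation-invariant subvarieties $V_1,\dots,V_n$ of $G$ put
\[
R_g(V_1,\dots,V_n)=\{\rho:\pi\to G \mid \rho(m_j)\in V_j \text{ for all } j\}.
\]
By an \emph{$\cO$-point} we mean a representation with values in $G(\cO)$.

\emph{Boundary data over $\cO_K$} means a tuple $C=(C_1,\dots,C_n)$ of $\cO_K$-points of the adjoint quotient $G\git G$. When $V_j$ is the fibre over $C_j$, we write $R_g(C)$ for the variety above. The relative character variety is $X_g(C)=R_g(C)\git G$. An $\cO$-point of $R_g(C)$ gives an $\cO$-point of the natural integral model of $X_g(C)$. The conjecture of \cite{CL} asserts, for curves, that the $\cO_L$-points of $X_g(C)$ are Zariski dense for some finite extension $L$ of $K$.

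Until Theorem \ref{thm:conj}, $G$ is simple and simply connected. The following is proved in Appendix \ref{irr}.

\begin{pro}\label{pro:irr}
If $g\ge2$ and $V_1,\dots,V_n$ are irreducible, then $R_g(V_1,\dots,V_n)$ is irreducible.
\end{pro}

Let $(\ ,\ )$ be the Killing form of $\fg=\mathrm{Lie}\,G(\bC)$. For $x\in G$ put $\fz(x)=\ker(\Ad\,x-1)$. Then
\begin{equation}\label{eq:perp}
(\Ad\,x-1)\fg=\fz(x)^\perp .
\end{equation}
Given $\rho$, a cocycle is a map $\phi:\pi\to\fg$ with $\phi(\gamma\gamma')=\phi(\gamma)+\Ad\rho(\gamma)\phi(\gamma')$. The coboundary of $X\in\fg$ is $\gamma\mapsto(\Ad\rho(\gamma)-1)X$. By (\ref{eq:perp}), $\phi$ is a coboundary on $\langle\gamma\rangle$ if and only if $\phi(\gamma)\perp\fz(\rho(\gamma))$.

We use the following standard facts \cite{Go,GHJW}. Let $\cC_1,\dots,\cC_n$ be conjugacy classes, and let $\rho\in R_g(\cC_1,\dots,\cC_n)$ fix no nonzero vector of $\fg$. Then $\rho$ is a smooth point. Its tangent space consists of the cocycles which are coboundaries on each $\langle m_j\rangle$, and the coboundaries are the vectors tangent to the conjugation orbit. On the quotient space, Poincar\'e duality gives a nondegenerate form $\omega$.

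A nonseparating simple closed curve $\alpha$ presents $\pi$ as an HNN extension. If $z$ centralizes $\rho(\alpha)$, multiplying the image of the stable letter by $z$ gives a new representation $\rho^{\alpha,z}$, the \emph{twist} of $\rho$. The $k$-th power of the Dehn twist along $\alpha$ corresponds to $z=\rho(\alpha)^k$. For $X\in\fz(\rho(\alpha))$, the tangent vector $\tau_{\alpha,X}$ to the curve $s\mapsto\rho^{\alpha,\exp sX}$ satisfies
\begin{equation}\label{eq:dual}
\omega(\tau_{\alpha,X},\phi)=\pm(X,\phi(\alpha)).
\end{equation}

\medskip
\noindent{\em Background on regular elements}

Let $T\subset B=TU$ be the standard torus and Borel subgroup, and $U^-$ the opposite unipotent subgroup. The Lie algebras of $T,B,U$ are $\ft,\fb,\fu$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots and $h$ the Coxeter number. We write $x_\beta$ for the root subgroups, and put
\[
x_i=x_{\alpha_i},\qquad y_i=x_{-\alpha_i},\qquad \dot s_i=x_i(1)y_i(-1)x_i(1).
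\]
The fundamental characters give $\chi=(\chi_1,\dots,\chi_r):G\to\bA^r$, which we identify with the adjoint quotient. An element $x$ is \emph{regular} if $\dim\fz(x)=r$. Over the open set of regular elements the spaces $\fz(x)$ form a vector bundle.

Put $c=s_1\cdots s_r$ and $\dot c=\dot s_1\cdots\dot s_r$. The \emph{Steinberg cross-section} is
\[
\sigma(t)=x_1(t_1)\dot s_1\cdots x_r(t_r)\dot s_r=v(t)\,\dot c .
\]
For any commutative ring $\cO$, the map $t\mapsto v(t)$ is a bijection from $\cO^r$ to $U_c(\cO)$, where $U_c$ is the group $U\cap\dot cU^-\dot c^{-1}$. Since the Dynkin diagram is a tree, any two orderings of the factors $x_i(t_i)\dot s_i$ are related by cyclic shifts and exchanges of commuting factors. They therefore give elements which are conjugate in $G(\cO)$.

\begin{thm}[\cite{St65}; for (iii) see also \cite{HL}]\label{thm:steinberg}
$ $

(i) The map $\chi\circ\sigma:\bA^r\to\bA^r$ is an isomorphism over $\bZ$.

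(ii) Every $\sigma(t)$ is regular. Each fibre of $\chi$ is irreducible, is a finite union of conjugacy classes, and contains exactly one regular class, which is dense in it.

(iii) The group $U$ acts freely by conjugation on $U\dot cU$.
\end{thm}

Steinberg proves (i) over every algebraically closed field, which implies the statement over $\bZ$.

\begin{thm}[\cite{Ko}; for (ii) see \cite{GH}, section 5]\label{thm:kostant}
$ $

(i) The element $c$ fixes no nonzero vector of $\ft$, and it has exactly $r$ orbits on the roots.

(ii) Let $r\ge2$. Split the simple roots into two sets $I,I'$, each consisting of mutually orthogonal roots, and list $I$ first. Then the roots are partitioned into sets $\cR(d_j)$, $j\in\bZ/2h$, with $c\,\cR(d_j)=\cR(d_{j+2})$. The positive roots are those with $1\le j\le h$, and $\cR(d_1)=I$, $\cR(d_h)=I'$.
\end{thm}

In \cite{GH} the $d_j$ are the rays of the Coxeter plane, and $U_c$ is the product of the groups of Stokes factors on $d_1$ and $d_2$.

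\begin{ex}\label{ex:A}
Let $G=SL_{r+1}$, with the usual ordering of the simple roots. Then $\sigma(t)$ is a companion matrix, up to signs. The group $U_c$ consists of the unipotent matrices which differ from the identity only in the first row. It is the unipotent radical of a parabolic subgroup whose Levi factor contains $\diag(1,SL_r)$. \qed
\end{ex}

\section{Cocycles and the Coxeter element}\label{cox}

We say that a statement holds for \emph{very general} $x$ if it holds outside a countable union of proper closed subvarieties. We call $x\in G$ \emph{full} if its powers are Zariski dense in a maximal torus. A very general element is full, and fullness depends only on $\chi(x)$.

\subsection{The Cartan subalgebra in apposition}

\begin{lm}\label{lm:span}
Every element of $\dot cT$ is regular, and $\sum_{t\in T}\fz(\dot ct)$ is the sum of all the root spaces.
\end{lm}

\begin{proof}
The element $\dot c=\sigma(0)$ is regular, so $\dim\fz(\dot c)=r$. By Theorem \ref{thm:kostant} (i), $\Ad\,\dot c$ has no fixed vector in $\ft$ and permutes the root spaces in $r$ cycles. Each cycle contributes at most one dimension to $\fz(\dot c)$, hence exactly one. The corresponding fixed vector has a nonzero component in every root space of its cycle.

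Since $c-1$ is invertible on $\ft$, the coset $\dot cT$ is a single orbit of $T$ under conjugation. The sum in question is therefore the span of $\Ad(T)\fz(\dot c)$. Distinct roots are distinct characters of $T$, so this span is the sum of all the root spaces.
\end{proof}

The space $\fz(\dot c)$ is Kostant's Cartan subalgebra in apposition to $\ft$. The cross-section allows us to transfer Lemma \ref{lm:span} to every regular class.

\begin{pro}\label{pro:cocycle}
Let $M\in G$ be regular and let $A\in G$ be very general. Let the free group $\langle a,m\rangle$ act on $\fg$ through $a\mapsto A$, $m\mapsto M$. Then there is no nonzero invariant vector. Moreover, a cocycle which is a coboundary on $\langle a\rangle$ and on each $\langle ma^k\rangle$, $k\neq0$, is a coboundary.
\end{pro}

\begin{proof}
For $x\in G$ let $S(x)$ be the sum of the spaces $\fz(xt)$ over those $t\in T$ for which $xt$ is regular. Let $\Omega$ be the set of $x$ such that
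\[
\Ad\,x-1 \text{ is injective on }\ft,\qquad \dim S(x)\ge\dim G-r .
\]
This set is Zariski open. It is stable under conjugation by $T$ and under right multiplication by $T$. By Lemma \ref{lm:span} it contains $\dot c$.

We claim that $\Omega$ contains every $\sigma(t)=v\dot c$. For $s\in T$ we have $s\sigma(t)s^{-1}\in(svs^{-1})\dot c\,T$. We can choose $s$ so that $svs^{-1}$ is as close to $1$ as we wish. Then $(svs^{-1})\dot c\in\Omega$, and the claim follows from the stability of $\Omega$.

Thus the class of $M$ meets $\Omega$, and so $x^{-1}Mx\in\Omega$ for all $x$ in a dense open set. Since $A$ is very general, we may conjugate $A$ and $M$ simultaneously so that $A$ is a full element of $T$ and $M\in\Omega$. Then $\fz(A)=\ft$, and the first assertion follows.

Let $\phi$ be a cocycle as in the statement. After subtracting a coboundary we have $\phi(a)=0$. Then $\phi(ma^k)=\phi(m)$, so $\phi(m)\perp\fz(MA^k)$ for all $k\ne0$. These powers of $A$ are Zariski dense in $T$, hence $\phi(m)\in S(M)^\perp$.

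For every $t\in T$ we have $(\Ad M-1)\ft=(\Ad(Mt)-1)\ft$. By (\ref{eq:perp}) this space lies in $S(M)^\perp$. It has dimension $r$, while $\dim S(M)^\perp\le r$, so the two are equal. Hence $\phi(m)=(\Ad M-1)X$ for some $X\in\ft$, and $\phi$ is the coboundary of $X$.
\end{proof}

\subsection{Three centralizers}

\begin{lm}\label{lm:borel}
We have $\fz(\sigma(t))\cap\fb=0$.
\end{lm}

\begin{proof}
Write $\sigma(t)=v\dot c$, and let $X\in\fb$ satisfy $\Ad(\dot c)X=\Ad(v^{-1})X$. Comparing components in $\ft$, we see that the component of $X$ in $\ft$ is fixed by $c$. It is therefore zero. So $X\in\fu$, and $X=0$ by Theorem \ref{thm:steinberg} (iii).
\end{proof}

\begin{pro}\label{pro:three}
Let $M_1,M_2$ be regular. For all $x$ in a dense open subset of $G$, the sum $\fz(M_1)+\Ad(x)\fz(M_2)+\fz(x)$ is direct.
\end{pro}

\begin{proof}
The condition is open among regular $x$, so it suffices to find one regular $x$ which satisfies it. By Lemma \ref{lm:borel}, the Borel subalgebras which meet $\fz(M_i)$ trivially form a dense open set. After a simultaneous conjugation we may therefore assume that $\fz(M_1)\cap\fb=0$ and $\fz(M_2)\cap\fb^-=0$, where $\fb^-$ is opposite to $\fb$.

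Let $\lambda$ be a regular dominant cocharacter of $T$ and take $x=\lambda(s)$. As $s\to\infty$, the space $\Ad(x)\fz(M_2)$ converges in the Grassmannian. Its limit $E$ is spanned by the components of highest $\lambda$-degree of the vectors of $\fz(M_2)$, so $E\subset\fu$. The sum $\fz(M_1)+E+\ft$ is direct. Hence so is the required sum, for large $s$.
\end{proof}

\section{Adding a handle}\label{handle}

In this section $\cO$ is the ring of integers of a number field and $g\ge2$. We fix conjugacy classes $\cC_1,\dots,\cC_n$, which need not be regular and may be central. We write $R_g=R_g(\cC_1,\dots,\cC_n)$, and denote by $Z$ the Zariski closure of the set of its $\cO$-points.

\subsection{Twist flows}

The group $G(\bZ)$ is Zariski dense in $G$, because it contains $x_\beta(\bZ)$ for every root $\beta$. Hence $Z$ and each of its irreducible components are stable under conjugation by $G$.

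\begin{lm}\label{lm:flow}
Let $W$ be an irreducible component of $Z$. Let $\alpha$ be a nonseparating simple closed curve such that $\rho\mapsto\chi(\rho(\alpha))$ is dominant on $W$. If $\rho\in W$, if $\rho(\alpha)$ is regular, and if $X\in\fz(\rho(\alpha))$, then $\rho^{\alpha,\exp X}\in W$.
\end{lm}

\begin{proof}
The Dehn twist along $\alpha$ preserves the set of $\cO$-points. It permutes the finitely many components of $Z$, so its $k$-th power preserves $W$ for some $k\ge1$.

Suppose first that $\rho(\alpha)$ is full. Then the powers of $\rho(\alpha)^k$ are Zariski dense in the maximal torus with Lie algebra $\fz(\rho(\alpha))$. So $\rho^{\alpha,z}\in W$ for all $z$ in that torus.

By dominance, $\rho(\alpha)$ is full for very general $\rho\in W$. Such $\rho$ are dense in $W$ for the classical topology. The general case follows by continuity, since the spaces $\fz(\rho(\alpha))$ form a vector bundle where $\rho(\alpha)$ is regular.
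\end{proof}

\subsection{From one point to a dense set}

Let $m$ be a simple loop in $\Sigma_{g-1,n}$, possibly a loop around a puncture, and put $\pi_0=\pi_1(\Sigma_{g-1,n})$. We obtain $\Sigma_{g,n}$ by attaching a tube whose two feet lie close together, on opposite sides of $m$. Let $b$ be the meridian of the tube. Let $a$ be the simple loop which runs through the tube and returns across $m$. Killing $b$ gives a surjection
\[
\pi\longrightarrow\Pi=\pi_0*\langle a\rangle .
\]

\begin{lm}\label{lm:curves}
Let $w\in\pi_0$, and let $x$ be $aw$ or $wa$. Then $x$ and all $mx^k$, $k\in\bZ$, are conjugate in $\Pi$ to images of nonseparating simple closed curves.
\end{lm}

\begin{proof}
The curves $a$ and $m$ cross exactly once. So both are nonseparating, and the images of $m$ under the powers of the Dehn twist along $a$ represent the elements $ma^k$. This proves the case $w=1$.

Sliding one foot of the tube around the loop $w$ gives a homeomorphism of $\Sigma_{g,n}$. Up to conjugation, it induces the automorphism of $\Pi$ which fixes $\pi_0$ and sends $a$ to $aw$ or $wa$, according to the foot and the direction chosen. The general case follows.
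\end{proof}

\begin{thm}\label{thm:handle}
Let $g\ge2$. Suppose that $R_{g-1}$ has an $\cO$-point $\rho_0$ which sends some simple loop $m$ to a regular element. Then the $\cO$-points are Zariski dense in $R_g$.
\end{thm}

\begin{proof}
Put $M=\rho_0(m)$. For $A\in G$ let $\rho_A$ be the representation of $\Pi$ which extends $\rho_0$ and sends $a$ to $A$. We regard it as a point of $R_g$. It is an $\cO$-point if $A\in G(\bZ)$. So the irreducible family $\{\rho_A\}$ lies in $Z$, hence in a component $W$ of $Z$.

Call a curve \emph{admissible} if it is one of the curves of Lemma \ref{lm:curves} representing $x$, or $mx^k$ with $k\ne0$. For such a curve $\alpha$, the map $A\mapsto\rho_A(\alpha)$ is dominant up to conjugacy, because translations and nonzero power maps of $G$ are dominant. Thus Lemma \ref{lm:flow} applies to every admissible curve.

Choose $A$ very general and put $\rho=\rho_A$. Since $\pi_0$ is countable, we may assume the following.

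(a) $\rho(\alpha)$ is regular for every admissible $\alpha$.

(b) Proposition \ref{pro:cocycle} holds for $(\rho(aw),M)$ and $(\rho(wa),M)$, for all $w\in\pi_0$.

(c) For all $w\in\pi_0$, the sum $\fz(M)+\Ad(A)\fz(M)+\fz(\rho(aw))$ is direct.

\noindent For (c), apply Proposition \ref{pro:three} with $M_1=M$, $M_2=\rho_0(w)^{-1}M\rho_0(w)$ and $x=A\rho_0(w)$. By (b), $\rho$ fixes no nonzero vector of $\fg$, so it is a smooth point of $R_g$.

We claim that the tangent space at $\rho$ is spanned by the coboundaries, the vectors $\tau_{b,X}$ with $X\in\fg$, and the vectors $\tau_{\alpha,X}$ with $\alpha$ admissible and $X\in\fz(\rho(\alpha))$. As $\omega$ is nondegenerate, it suffices to show that a cocycle $\phi$ which is orthogonal to all of these is a coboundary.

By (\ref{eq:dual}), $\phi(b)=0$. Since also $\rho(b)=1$, the cocycle $\phi$ factors through $\Pi$. Again by (\ref{eq:dual}), $\phi$ is a coboundary on the cyclic group generated by any admissible curve. By (b), it is then a coboundary on each of the groups $\langle aw,m\rangle$ and $\langle wa,m\rangle$. Taking $w=1$, we may normalize $\phi$ so that $\phi(a)=\phi(m)=0$.

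Now let $w\in\pi_0$. Let $\phi$ be the coboundary of $X$ on $\langle aw,m\rangle$, and of $X'$ on $\langle wa,m\rangle$. Since $\phi(m)=0$, both $X$ and $X'$ lie in $\fz(M)$. Since $\phi(a)=0$, we have
\[
\Ad(A)\phi(w)=(\Ad\rho(aw)-1)X,\qquad \phi(w)=(\Ad\rho(wa)-1)X' .
\]
Applying $\Ad A$ to the second equation and subtracting it from the first gives
\[
(\Ad\rho(aw)-1)\,(X-\Ad(A)X')=0 .
\]
By (c), $X=0$. Hence $\phi(w)=0$ for all $w\in\pi_0$, and so $\phi=0$. This proves the claim.

Choose finitely many vectors $\tau_{\alpha_i,X_i}$, with $\alpha_i$ admissible, which suffice for the claim. Extend each $X_i$ to a holomorphic section $X_i(\rho')\in\fz(\rho'(\alpha_i))$, defined for $\rho'$ near $\rho$. Consider the holomorphic map which starts from $\rho_{A'}$ with $A'$ near $A$, twists successively along the $\alpha_i$ by $\exp(s_iX_i)$ with $s_i$ small, and then conjugates by an element of $G$. By Lemma \ref{lm:flow} it takes values in $W$.

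Varying $A'$ gives the vectors $\tau_{b,X}$, modulo coboundaries. So by the claim this map is a submersion at the base point, and $W$ contains a nonempty open subset of $R_g$ for the classical topology. By Proposition \ref{pro:irr}, $W=R_g$.
\end{proof}

\section{Lie-theoretic construction of integral points}\label{exist}

It remains to find the point $\rho_0$. In this section $\cO$ is any commutative ring. We shall use repeatedly the fact that the product of a conjugate of $A$ and a conjugate of $A^{-1}$ is a commutator. This is the usual device for producing commutators over fields (see \cite{EG}). Over a ring, the difficulty is to prove that the conjugating elements exist.

\subsection{Commutators in the cross-section}

\begin{lm}\label{lm:rad}
Let $N,N^-$ be the unipotent radicals of opposite standard parabolic subgroups of a Chevalley group. Let $A$ be an $\cO$-point of their common Levi subgroup, such that $1-\Ad A$ is invertible on $\fn(\cO)$ and $\fn^-(\cO)$. Then every element of $N(\cO)A$ is conjugate to $A$ by $N(\cO)$. Moreover, every element of $N(\cO)N^-(\cO)$ is a commutator of $\cO$-points.
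\end{lm}

\begin{proof}
Let $N=N_1\supset N_2\supset\cdots$ be the filtration by the level of the roots. Its successive quotients are the graded pieces of $\fn(\cO)$, on which $A$ acts by $\Ad A$. Let $\nu,\nu'\in N_k(\cO)$. Conjugating $\nu A$ by $\nu'$ changes the class of $\nu$ modulo $N_{k+1}$ by $(1-\Ad A)\nu'$. We can therefore make this class vanish, and the first assertion follows by induction.

The same argument shows that every element of $A^{-1}N^-(\cO)$ is conjugate to $A^{-1}$. The second assertion follows by writing $\nu\nu^-=(\nu A)(A^{-1}\nu^-)$.
\end{proof}

For $u\in U(\cO)$, let $e_i(u)\in\cO$ be the coordinate of $u$ along $\alpha_i$. Each $e_i$ is a homomorphism.

\begin{lm}\label{lm:headtail}
Let $h\ge4$, and order the simple roots as in Theorem \ref{thm:kostant} (ii). For any $t\in\cO^r$, the element $\sigma(t)$ is conjugate in $G(\cO)$ to an element $u\dot c$, where $u\in U(\cO)$ has arbitrarily prescribed coordinates $e_1(u),\dots,e_r(u)\in\cO$.
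\end{lm}

\begin{proof}
If $\beta$ and $c\beta$ are positive roots, then
\[
x_\beta(-s)\,u\dot c\,x_\beta(s)=x_\beta(-s)\,u\,x_{c\beta}(\pm s)\,\dot c .
\]
If $\alpha_i\in\cR(d_1)$, take $\beta=\alpha_i$. Then $c\beta\in\cR(d_3)$ is positive and not simple, because $h>3$. If $\alpha_i\in\cR(d_h)$, take $\beta=c^{-1}\alpha_i$. This root lies in $\cR(d_{h-2})$, so it too is positive and not simple. In either case the conjugation changes $e_i(u)$ by $\pm s$, and leaves the other $e_j(u)$ unchanged.
\end{proof}

\begin{pro}\label{pro:typeA}
Let $G=SL_{r+1}$ with $r\ge2$, and use the ordering of Example \ref{ex:A}. Then every element of $U_c(\cO)$ and every element of $\sigma(\cO^r)$ is a commutator in $G(\cO)$.
\end{pro}

\begin{proof}
Let $P\in SL_r(\bZ)$ be the companion matrix of $\lambda^r-(-1)^r\lambda+(-1)^r$. Then $\det(1-P)=1$. Lemma \ref{lm:rad} applies with $N=U_c$ and $A=\diag(1,P)$, and gives the assertion for $U_c(\cO)$.

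Next consider $\sigma(t)$ when $r=2$. Put $Q=\left(\begin{smallmatrix}1&1\\-1&0\end{smallmatrix}\right)$, so that $\det(1-Q)=1$, and let
\[
A_1=x_1(-1)\dot s_1=\diag(Q,1),\qquad A_2=x_2(-1)\dot s_2=\diag(1,Q).
\]
We have $\sigma(t)=vA_1A_2$ with $v\in U_c(\cO)$, and this is conjugate to $(A_2v)A_1$. By Lemma \ref{lm:rad}, $A_2v$ is conjugate to $A_2$. Exchanging the two coordinates conjugates $Q$ to $Q^{-1}$, so $A_2$ is conjugate to $A_1^{-1}$ in $SL_3(\bZ)$. Hence $\sigma(t)$ is a commutator.

Finally let $r\ge3$, so that $h\ge4$. The conjugacy class of $\sigma(t)$ does not depend on the ordering, so we may use that of Theorem \ref{thm:kostant} (ii). Put
\[
y=y_1(-1)\cdots y_r(-1),
\]
with the factors in this order. Since $y_i(-1)=x_i(-1)\dot s_ix_i(-1)$ and $s_1\cdots s_r$ is reduced, we have $y=u_1\dot cu_2$ with $u_1,u_2\in U(\bZ)$.

Let $\dot w_0\in G(\bZ)$ represent the longest element of the Weyl group. Then $y'=\dot w_0y^{-1}\dot w_0^{-1}$ lies in $U(\bZ)$, and $e_i(y')=\pm1$ for all $i$. By Lemma \ref{lm:headtail}, $\sigma(t)$ is conjugate to an element $u_0\dot c$ for which $u=u_2^{-1}u_0u_1^{-1}$ satisfies $e_i(u)=e_i(y')$ for all $i$. Hence $\sigma(t)$ is conjugate to $u_2^{-1}u_0\dot cu_2=uy$.

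Two upper unitriangular matrices with the same superdiagonal, consisting of units, are conjugate by $U(\cO)$. Indeed, applying the powers of $u-1$ to the last basis vector gives a triangular basis in which $u$ is a Jordan block, and the diagonal of this basis depends only on the superdiagonal of $u$. So $u$ is conjugate to $y'$, and therefore to $y^{-1}$. It follows that $uy$ is a commutator.
\end{proof}

\begin{pro}\label{pro:node}
Let $\alpha_i$ lie in a subdiagram of type $A_2$, $B_3$ or $C_3$ whose remaining nodes form a diagram of type $A_1$, $A_2$ or $A_2$ respectively. Then $x_i(t)$ and $x_i(t)\dot s_i$ are commutators in $G(\cO)$, for all $t\in\cO$.
\end{pro}

\begin{proof}
Work in the subgroup corresponding to the subdiagram. Let $N,N^-$ be the radicals of its maximal parabolic subgroups associated to $\alpha_i$. Then $x_i(t)\in N(\cO)$, and $x_i(t)\dot s_i$ is conjugate to $x_i(t+2)y_i(-1)\in N(\cO)N^-(\cO)$. It suffices to find an element $A$ as in Lemma \ref{lm:rad}.

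In type $A_2$, take $A=Q\in SL_2(\bZ)$. In types $B_3$ and $C_3$, take for $A\in SL_3(\bZ)$ the companion matrix of $\lambda^3-\lambda-1$, with eigenvalues $\lambda_1,\lambda_2,\lambda_3$. The eigenvalues of $\Ad A$ on $\fn$ and $\fn^-$ are among the numbers $\lambda_j^{\pm1}$ and $(\lambda_j\lambda_k)^{\pm1}$. Since $\lambda_1\lambda_2\lambda_3=1$, each of them is of the form $\lambda_j^{\pm1}$ or $\lambda_j^{\pm2}$. The polynomial takes the value $-1$ at $\lambda=\pm1$, so $1-\lambda_j$ and $1+\lambda_j$ are units. Hence $\det(1-\Ad A)=\pm1$ on $\fn$ and on $\fn^-$.
\end{proof}

\subsection{Arbitrary boundary data}

\begin{thm}\label{thm:exist}
Let $n\ge1$ and $C_1,\dots,C_n\in\cO^r$. There are elements $M_j\in G(\cO)$ with $\chi(M_j)=C_j$, each of the form $\sigma(t)^{\pm1}$, such that $M_1\cdots M_n$ is

(i) a commutator in $G(\cO)$, if $G=SL_{r+1}$ and $r\ge2$;

(ii) a product of two commutators in $G(\cO)$, if $r\ge3$.
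\end{thm}

\begin{proof}
Inversion permutes the fundamental characters. So by Theorem \ref{thm:steinberg} (i), we may take $M_j\in\sigma(\cO^r)$ for odd $j$ and $M_j\in\sigma(\cO^r)^{-1}$ for even $j$, with $\chi(M_j)=C_j$. Since $\sigma(\cO^r)=U_c(\cO)\dot c$ and $U_c$ is a group, the product $M_1\cdots M_n$ lies in $U_c(\cO)$ if $n$ is even, and in $\sigma(\cO^r)$ if $n$ is odd. Statement (i) now follows from Proposition \ref{pro:typeA}.

For (ii) we may assume that $G$ is not of type $A$. Divide the Dynkin diagram into two parts $J_1,J_2$ as follows. In type $F_4$, take the two subdiagrams of type $A_2$. In types $B_r,C_r,D_r,E_r$, take a subdiagram of type $A_{r-1}$ and the remaining node; Proposition \ref{pro:node} applies to that node. List $J_1$ before $J_2$, each in its usual order. With the evident notation,
\[
\sigma(t)=\sigma_{J_1}(t)\,\sigma_{J_2}(t),\qquad
v(t)=v_{J_1}(t)\cdot\dot c_{J_1}v_{J_2}(t)\dot c_{J_1}^{-1}.
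\]
By Propositions \ref{pro:typeA} and \ref{pro:node}, both factors in each product are commutators.
\end{proof}

\section{Integral points for curves}\label{appl}

We can now prove the three statements of the introduction.

\begin{thm}\label{thm:main}
Let $G$ be simple and simply connected, of rank $r$. Let $K$ be a number field and let $C$ be boundary data over $\cO_K$. Assume one of the following:

(i) $n=0$ and $g\ge2$;

(ii) $G=SL_{r+1}$, $r\ge2$, and $g\ge2$;

(iii) $r\ge3$ and $g\ge3$.

\noindent Then the representations with values in $G(\cO_K)$ are Zariski dense in $R_g(C)$, and their images are Zariski dense in $X_g(C)$.
\end{thm}

\begin{proof}
Let $\cC_j$ be the regular class in $\chi^{-1}(C_j)$. By Theorem \ref{thm:steinberg} (ii) and Proposition \ref{pro:irr}, $R_g(C)$ is irreducible. So its open subset $R_g(\cC_1,\dots,\cC_n)$ is dense as soon as it is nonempty. It therefore suffices to verify the hypothesis of Theorem \ref{thm:handle}.

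If $n=0$, let $\rho_0$ send $a_1$ to $\dot c$ and the other generators to $1$, and take $m=a_1$. If $n\ge1$, Theorem \ref{thm:exist} gives an $\cO_K$-point in genus $1$ in case (ii), and in genus $2$ in case (iii). Sending any further generators to $1$ gives an $\cO_K$-point in genus $g-1$. We take $m=m_1$, whose image is regular.
\end{proof}

\begin{rem}
When $n\ge1$, some condition on $G$ is necessary. The commutator subgroup of $SL_2(\bZ)$ is torsion-free. So for $n=1$ and boundary trace $0$ there is no representation into $SL_2(\bZ)$, whatever the genus. We do not claim that the bounds on $g$ in (ii) and (iii) are sharp, and we leave open the punctured case for $Sp_4$ and $G_2$ without field extension.
\end{rem}

Let $\bar\bZ$ be the ring of all algebraic integers. If the image of $t\in T$ in $G\git G$ is integral, then $t\in T(\bar\bZ)$, because the eigenvalues of $t$ in every representation are algebraic integers. This holds for any Chevalley group.

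\begin{thm}\label{thm:classes}
Let $G$ be simple and simply connected, and let $\cC_1,\dots,\cC_n$ be conjugacy classes with $\chi(\cC_j)\in\bar\bZ^r$. Assume that $g\ge3$, or that $g\ge2$ and all $\cC_j$ are semisimple. Then the $\cO_L$-points are Zariski dense in $R_g(\cC_1,\dots,\cC_n)$ for some number field $L$.
\end{thm}

\begin{proof}
Each $\cC_j$ contains an element of $B(\bar\bQ)$, whose component in $T$ is integral. Conjugating by $\lambda(k)$, with $\lambda$ a regular dominant cocharacter and $k$ a sufficiently divisible integer, gives an element $M_j\in B(\bar\bZ)$. If $\cC_j$ is semisimple we take $M_j\in T(\bar\bZ)$. Write $(M_1\cdots M_n)^{-1}=tu$ with $t\in T(\bar\bZ)$ and $u\in U(\bar\bZ)$.

The map $s\mapsto[\dot c,s]$ is an isogeny of $T$, and the group $\bar\bZ^\times$ is divisible. Hence $t=[\dot c,s]$ for some $s\in T(\bar\bZ)$. In the semisimple case $u=1$, and we obtain a point in genus $1$.

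In general, let $p,q>2h$ be distinct primes and let $\zeta$ be a root of unity of order $pq$. Let $A\in T(\bar\bZ)$ be the value at $\zeta$ of the sum of the positive coroots. For every root $\beta$, the number $\beta(A)$ has order $pq$, so $1-\beta(A)$ is a unit. By Lemma \ref{lm:rad}, $u$ is a commutator, and we obtain a point in genus $2$.

In both cases the point is defined over some $\cO_L$, and it sends $a_1$ to the regular element $\dot c$. Theorem \ref{thm:handle} completes the proof.
\end{proof}

\begin{thm}\label{thm:conj}
Let $G$ be any Chevalley group, let $g,n\ge0$, and let $C$ be boundary data over $\cO_K$. There is a finite extension $L$ of $K$ such that the representations with values in $G(\cO_L)$ have Zariski dense image in $X_g(C)$.
\end{thm}

\begin{proof}
We may always enlarge $L$. In particular we assume that $\cO_L$ has a unit of infinite order, so that $\cO_L$-points are Zariski dense in every split torus. The case $n\ge1$ is Proposition \ref{pro:punctured}, and the case $g=n=0$ is trivial.

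Let $n=0$ and $g\ge2$. There is a central isogeny $S\times G_1\times\cdots\times G_k\to G$ over $\bZ$, where $S$ is a split torus and the $G_i$ are simple and simply connected. Lift the images of the generators of $\pi$. The product of the commutators of the lifts is an element $(1,z_1,\dots,z_k)$ of the finite kernel. Hence $\mathrm{Hom}(\pi,G)$ is the union of the images of finitely many varieties
\[
S^{2g}\times\prod_i R_g(\{z_i^{-1}\}),
\]
where the $i$-th factor is formed in $G_i$. Theorem \ref{thm:classes} applies to each of these factors.

Finally let $n=0$ and $g=1$. Every point of the character variety is represented by a pair $(A,A')$ of commuting semisimple elements. Conjugation by $A'$ is a semisimple automorphism of the identity component of the centralizer of $A$. It therefore preserves a maximal torus of that group (\cite{St68}, Theorem 7.5), and this torus contains $A$. After conjugation, $(A,A')\in T^w\times\dot wT$ for some element $w$ of the Weyl group. Conversely, every pair in this set commutes. Each of these finitely many sets is a finite union of translates of split tori by $\bar\bZ$-points, so its $\cO_L$-points are Zariski dense when $L$ is large enough.
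\end{proof}

\begin{rem}
The argument for $n=0$, $g\ge2$ also applies to the fundamental group of a closed orientable orbifold with underlying genus at least $2$. The lifts of the elliptic generators then lie in finitely many classes of finite order, and Theorem \ref{thm:classes} allows such classes. Hence the conjecture also holds for every smooth projective variety with such a fundamental group.
\end{rem}

\appendix

\section{Irreducibility}\label{irr}

We prove Proposition \ref{pro:irr} by counting points, as in \cite{LS2}. For closed surfaces the result goes back to Li \cite{Li}. Put $d=\dim G$, and let $\mu:G^{2g}\to G$ be the product of $g$ commutators.

By the formula of Frobenius, the fibre of $\mu$ over $x\in G(\mathbb F_q)$ has
\[
|G(\mathbb F_q)|^{2g-1}\sum_\psi\frac{\psi(x)}{\psi(1)^{2g-1}}
\]
rational points, where $\psi$ runs over the irreducible characters of $G(\mathbb F_q)$. Theorem 1.1 of \cite{LS1} states that $\sum_\psi\psi(1)^{-s}\to1$ as $q\to\infty$, for each $s>2/h$. We have $|\psi(x)|\le\psi(1)$ and $2g-2>2/h$. So the number of points is $(1+o(1))q^{(2g-1)d}$, uniformly in $x$.

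Now let $x\in G(\bar\bQ)$. Choose a number field over which $x$ and the irreducible components of $\mu^{-1}(x)$ are defined, and reduce modulo large primes. The Lang--Weil estimate shows that $\mu^{-1}(x)$ has dimension $(2g-1)d$, and has exactly one component of that dimension. No component of a fibre of $\mu$ can have smaller dimension. Thus $\mu^{-1}(x)$ is irreducible. By constructibility the same holds for every complex $x$.

It follows that the projection $R_g(V_1,\dots,V_n)\to V_1\times\cdots\times V_n$ has irreducible fibres of dimension $(2g-1)d$. On the other hand, $R_g(V_1,\dots,V_n)$ is a fibre of a morphism from the irreducible variety $G^{2g}\times\prod V_j$ to $G$. So each of its components has dimension at least $(2g-1)d+\sum\dim V_j$. Every component therefore dominates $\prod V_j$ and contains a general fibre. Hence there is only one component. \qed

\section{Punctured curves and galleries}\label{gal}

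Here $G$ is any Chevalley group. For each $w$ in the Weyl group we fix the representative $\dot w$ given by the product of the $\dot s_i$ along a reduced word. By a \emph{cell} we mean a scheme $\mathbb G_m^k\times\bA^l$ over $\bZ$. All morphisms from cells are defined over $\bZ$. The first lemma is an integral form of Deodhar's decomposition \cite{De}.

\begin{lm}\label{lm:deodhar}
Fix indices $i_1,\dots,i_p$, and for $z\in\bA^p$ put
\[
f_q(z)=x_{i_1}(z_1)\dot s_{i_1}\cdots x_{i_q}(z_q)\dot s_{i_q}\qquad(0\le q\le p).
\]
Then $\bC^p$ is covered by the images of finitely many morphisms from cells $S\to\bA^p$, on each of which $f_p=u\dot wb$. Here $w$ is constant, and $u:S\to U$, $b:S\to B$ are morphisms.
\end{lm}

\begin{proof}
We use induction on $p$. Suppose that $f_p=u\dot wb$ on $S$, and append a factor $x_i(z)\dot s_i$. We have $b\,x_i(z)\dot s_i=x_i(z')\dot s_i\,b'$, where $b'$ is a morphism to $B$ and $z'=\epsilon z+\eta$. Here $\eta$ is a regular function on $S$ and $\epsilon$ is an invertible one. So we may use $z'$ as the new coordinate.

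If $w\alpha_i>0$, then $\dot wx_i(z')\dot s_i\in U\dot w\dot s_i$, and we take the cell $S\times\bA^1$. If $w\alpha_i<0$, we take two cells. On $S\times\{0\}$ the new element lies in $U\dot w\dot s_iB$. On $S\times\mathbb G_m$ we have $x_i(z')\dot s_i\in y_i(1/z')B$ and $\dot wy_i(1/z')\in U\dot w$.
\end{proof}

\begin{pro}\label{pro:punctured}
Theorem \ref{thm:conj} holds when $n\ge1$.
\end{pro}

\begin{proof}
We may assume that $\pi$ is nontrivial. Cut $\Sigma_{g,n}$ along $k=2g+n-1$ arcs ending at the punctures, so as to obtain a polygon with $2k$ sides. Side $i$ runs from vertex $i$ to vertex $i+1$, and is paired with a side $i'$. The side pairings $\gamma_i=\gamma_{i'}^{-1}$ generate $\pi$ freely.

Given $\rho$, choose an invariant flag for the monodromy at each puncture, as in \cite{FG}. This gives flags $F_1,\dots,F_{2k}\in G/B$ with
\begin{equation}\label{eq:pairing}
\rho(\gamma_i)F_i=F_{i'+1},\qquad\rho(\gamma_i)F_{i+1}=F_{i'} .
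\end{equation}
After conjugation, $F_1=B$. Let $w_i$ be the relative position of $(F_i,F_{i+1})$, so that $w_{i'}=w_i^{-1}$. There are finitely many possibilities for the $w_i$, and we fix one.

Concatenate reduced words for $w_1,\dots,w_{2k}$. The polygon of flags refines to a gallery $(f_q(z)B)_q$ of this type, with $f_p(z)\in B$. Thus $z$ lies in the image of a cell $S$ of Lemma \ref{lm:deodhar} for which $w=1$.

If side $i$ corresponds to the indices from $q$ to $q'$, then $f_q^{-1}f_{q'}=u_i\dot w_i$ for a morphism $u_i:S\to U$, because the word is reduced. Putting $\kappa_i=f_qu_i$, we obtain morphisms $\kappa_i:S\to G$ with $F_i=\kappa_iB$ and $F_{i+1}=\kappa_i\dot w_iB$. The solutions of (\ref{eq:pairing}) are precisely
\[
\rho(\gamma_i)=\kappa_{i'}\dot w_{i'}\,\beta_i\,\kappa_i^{-1},\qquad\beta_i\in B\cap\dot w_iB\dot w_i^{-1},
\]
with one free choice of $\beta_i$ for each pair of sides. The group $B\cap\dot w_iB\dot w_i^{-1}$ is itself a cell.

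We conclude that, up to conjugation, every representation comes from one of finitely many cells $S'$ mapping to $\mathrm{Hom}(\pi,G)$. On each $S'$, the monodromy at a puncture, conjugated by the appropriate $\kappa_i$, is a morphism to $B$. Let $\theta:S'\to T^n$ collect the components in $T$ of these morphisms. The invertible functions on a cell are monomials up to sign, so the coordinates of $\theta$ are of this form.

The boundary data equal $C$ exactly when $\theta$ takes a value in a certain finite subset of $T(\bar\bZ)^n$. After a monomial change of the torus coordinates of $S'$, each nonempty fibre over this subset is defined by equations $z_j^{d_j}=\epsilon_j$, with $d_j\ge1$ and $\epsilon_j\in\bar\bZ^\times$. Such a fibre is a finite union of cells, obtained by setting some of the coordinates equal to algebraic units. Let $L$ contain $K$, all of these finitely many units, and a unit of infinite order. Then the $\cO_L$-points are Zariski dense in all the fibres, and the images of the fibres cover $X_g(C)$.
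\end{proof}

\begin{thebibliography}{99}

\bibitem{Au} J. Audibert, \emph{Zariski-dense surface groups in non-uniform lattices of split real Lie groups}, arXiv:2206.01123.

\bibitem{AZ} J. Audibert and M. Zshornack, \emph{Rational approximation for Hitchin representations}, arXiv:2310.15121.

\bibitem{CL} S. Coccia and D. Litt, \emph{Density of integral points in the Betti moduli of quasi-projective varieties}, preprint, 2025.

\bibitem{dJE} J. de Jong and H. Esnault, \emph{Integrality of the Betti moduli space}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem{De} V. Deodhar, \emph{On some geometric aspects of Bruhat orderings I}, Invent. Math. 79 (1985).

\bibitem{EG} E. Ellers and N. Gordeev, \emph{On the conjectures of J. Thompson and O. Ore}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem{FG} V. Fock and A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

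\bibitem{GS} A. Ghosh and P. Sarnak, \emph{Integral points on Markoff type cubic surfaces}, Invent. Math. 229 (2022).

\bibitem{Go} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

\bibitem{GX} W. Goldman and E. Xia, \emph{Ergodicity of mapping class group actions on $SU(2)$-character varieties}, in Geometry, Rigidity, and Group Actions, Univ. Chicago Press, 2011.

\bibitem{GH} M. Guest and N.-K. Ho, \emph{Kostant, Steinberg, and the Stokes matrices of the tt*-Toda equations}, arXiv:1802.01126.

\bibitem{GHJW} K. Guruprasad, J. Huebschmann, L. Jeffrey and A. Weinstein, \emph{Group systems, groupoids, and moduli spaces of parabolic bundles}, Duke Math. J. 89 (1997).

\bibitem{HL} X. He and G. Lusztig, \emph{A generalization of Steinberg's cross section}, J. Amer. Math. Soc. 25 (2012).

\bibitem{Ko} B. Kostant, \emph{The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group}, Amer. J. Math. 81 (1959).

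\bibitem{Li} J. Li, \emph{The space of surface group representations}, Manuscripta Math. 78 (1993).

\bibitem{LS1} M. Liebeck and A. Shalev, \emph{Character degrees and random walks in finite groups of Lie type}, Proc. London Math. Soc. 90 (2005).

\bibitem{LS2} M. Liebeck and A. Shalev, \emph{Fuchsian groups, finite simple groups and representation varieties}, Invent. Math. 159 (2005).

\bibitem{LT} D. Long and M. Thistlethwaite, \emph{Zariski dense surface groups in $SL(2k+1,\bZ)$}, Geom. Topol. 28 (2024).

\bibitem{Me} A. Mellit, \emph{Cell decompositions of character varieties}, arXiv:1905.10685.

\bibitem{Si} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem{St65} R. Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965).

\bibitem{St68} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).

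\bibitem{Wh} J. P. Whang, \emph{Nonlinear descent on moduli of local systems}, Israel J. Math. 240 (2020).

\end{thebibliography}

\end{document}
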